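\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,titlesec}
\usepackage[margin=2.3cm]{geometry}

\titleformat{\section}[block]{\filcenter\large\bfseries}{\thesection.}{1em}{}
\titleformat{\subsection}[runin]{\itshape}{\textup{\bfseries\thesubsection.}}{.5em}{}
\titleformat{\subsubsection}[runin]{\itshape}{\textup{\bfseries\thesubsubsection.}}{.5em}{}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\kbar}{{\bar k}}
\newcommand{\Zl}{\overline{\Z}_\ell}
\newcommand{\Ql}{\overline{\Q}_\ell}
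\newcommand{\HH}{\mathrm{H}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\begin{center}
\textbf{\Large Congruences between arithmetic representations}
\bigskip

{\large (with an answer to a question of Kadets and Litt)}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{quote}\small
\textbf{Abstract.} Let $X$ be a geometrically normal variety over a finitely generated field~$k$ of arbitrary characteristic. We show that an arithmetic $\ell$-adic representation of $\pi_1(X_\kbar)$, of any rank, is unipotent as soon as it is trivial modulo~$\ell^N$ for some $N>c_X/\log\ell$. This removes the hypothesis on the characteristic from a theorem of Cadoret and Moonen and from its refinement by Litt. For a curve with good reduction over~$\F_q$ we obtain the bound $c\log q/\log\ell$, where $c$ depends only on the genus and the number of punctures, and we prove that this is optimal up to the value of~$c$. We also prove, without the Tate conjecture, a similar result in which the trivial representation is replaced by one of geometric origin.
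\end{quote}

\section*{Introduction}

\noindent
Let $k$ be a finitely generated field, let $X$ be a variety over~$k$ such that $X_\kbar$ is normal and connected, and let $\ell\neq\operatorname{char}(k)$ be a prime number. A continuous representation $\tau\colon\pi_1(X_\kbar)\to\GL_n(\Zl)$ is called \emph{arithmetic} if $\tau\otimes\Ql$ is a subquotient of the restriction of a continuous representation of $\pi_1(X_{k'})$, for some finite extension $k'$ of~$k$. Monodromy representations of smooth proper families have this property. Put
\[
N(X,\ell)=\sup\bigl\{N\in\mathbb{R}_{>0}\bigm|\text{some non-unipotent arithmetic $\tau$ is trivial modulo $\ell^N$}\bigr\},
\]
with $\sup\emptyset=0$. The rank of~$\tau$ is not restricted.

In characteristic~$0$, Litt~\cite{Litt1} discovered that this supremum, taken over representations with coefficients in~$\Z_\ell$, is finite. Cadoret and Moonen (\cite{CM}, Theorem~B) made this uniform in~$\ell$: for $\ell$ large, such a representation is unipotent if it is trivial modulo~$\ell$. They derive this from their theorem that the Galois image on $\HH^1(X_\kbar,\Z_\ell)$ has bounded index in its Zariski closure. Litt (\cite{Litt2}, Theorem~1.1.13) proved the stronger statement that $N(X,\ell)\to0$ for $\ell\to\infty$.

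These arguments need many homotheties in the Galois image, and over a finite field these are in general not available. In positive characteristic, Litt gave an explicit bound for curves of genus~$0$ (\cite{Litt0}, Section~1.1), and Kadets and Litt~\cite{KL} proved that $N(X,\ell)$ is finite for every curve. They leave open the question whether $N(X,\ell)$ is even bounded in~$\ell$; see \cite{KL}, Section~1.2. Our main result answers this.
\medskip

\noindent
\textbf{Theorem A.} \emph{Let $X/k$ be as above, in any characteristic.}

(i) \emph{There is a constant $c_X$ such that $N(X,\ell)\leq c_X/\log\ell$ for all $\ell\neq\operatorname{char}(k)$. In particular, for $\ell$ large every arithmetic representation that is trivial modulo~$\ell$ is unipotent.}

(ii) \emph{If $X$ is a smooth curve of genus~$g$ with $r$ punctures that has good reduction over~$\F_q$, then}
\[
N(X,\ell)\leq c(g,r)\cdot\frac{\log q}{\log\ell}\qquad\text{\emph{for all} }\ell\nmid q,
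\]
\emph{where $c(g,r)$ is effectively computable and depends only on $g$ and~$r$.}
\medskip

\noindent
Part~(ii) also gives new information in characteristic~$0$. For a fixed~$X$ the homothety method yields a faster decay in~$\ell$, but its constants depend on the size of the Galois images, and the effective results on these (see~\cite{Zywina}) involve the height of the Jacobian and the degree of the base field. By~(ii), the conclusion of Cadoret and Moonen holds for all $\ell>q^{c(g,r)}$, simultaneously for all curves of the given type with good reduction over~$\F_q$. We neither use nor strengthen their theorem on Galois images.

Section~\ref{sec:Upper} contains the proof (Theorem~\ref{thm:Main} and Corollary~\ref{cor:General}). The idea of looking for Galois eigenvectors in a convergent group ring is due to Litt. The idea of producing them by linearizing Frobenius, with the help of Yu's bounds for linear forms in logarithms, is due to Kadets and Litt, who build on work of Herman and Yoccoz~\cite{HY}. The difficulty is that Yu's bounds deteriorate as $\ell$ grows. We express the radius of linearization as a sum over dyadic scales, in the manner of Brjuno~\cite{Brjuno}, and apply Yu's theorem only to the tail of this sum. The new point is Lemma~\ref{lem:Sum}, in which a lattice argument shows that only boundedly many of the other scales contribute significantly.

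In Section~\ref{sec:Lower} we show that the bound in~(ii) has the correct order of magnitude, and that no bound in terms of the genus or the gonality exists.
\medskip

\noindent
\textbf{Theorem B.} (i) \emph{There is an absolute constant $c_0>0$ such that for every odd prime~$\ell$ there are infinitely many primes~$q$ for which some curve $X=\PP^1\setminus\{0,1,z,\infty\}$ over~$\F_q$ has $N(X,\ell)\geq c_0\log q/\log\ell$.}

(ii) \emph{For every prime~$\ell$, the numbers $N(X,\ell)$ are unbounded when $X$ ranges over the dense open subsets of\/~$\PP^1_\Q$.}
\medskip

\noindent
Two questions are not settled here: whether $N(X,\ell)=o(1/\log\ell)$ for a fixed~$X$ in positive characteristic, and whether in characteristic~$0$ there is a bound in terms of $g$ and~$r$ alone.

One may also ask how close an arithmetic representation can be to a given representation of geometric origin. In characteristic~$0$, Litt obtained a bound for this, as a weak form of the Frey--Mazur conjecture. He showed that it tends to~$0$ for $\ell\to\infty$ if the monodromy is finite or if the Tate conjecture holds (\cite{Litt2}, Section~1.1). In Section~\ref{sec:FM} we remove these hypotheses, as well as the one on the characteristic.
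\medskip

\noindent
\textbf{Theorem C.} \emph{Let $X/k$ be as above, let $f\colon Y\to X$ be smooth and proper, and let $i\geq0$. There are constants $c$ and~$\ell_0$ such that the following holds for all $\ell\geq\ell_0$. Let $\rho,\tau\colon\pi_1(X_\kbar)\to\GL_n(\Zl)$ be such that $\rho$ is a constituent of\/ $\mathrm{R}^if_*\Ql$ with irreducible reduction and $\tau$ is arithmetic. If\/ $\Tr(\tau)\equiv\Tr(\rho)$ modulo~$\ell^N$ for some $N>c/\log\ell$, then $\tau\cong\rho$.}

\subsection*{Notation and conventions.}
We write $v$ for the valuation on~$\Ql$ with $v(\ell)=1$. The valuation of a vector or matrix is the minimum of the valuations of its entries, and $a\equiv b$ modulo~$\ell^N$ means $v(a-b)\geq N$. By~$\cO$ we denote the ring of integers of a sufficiently large finite extension~$L$ of~$\Q_\ell$. Every continuous representation of a profinite group over~$\Zl$ is defined over such a ring, and none of our constants depends on it. Base points are suppressed.

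We often use the following fact. If $\tau'$ is an irreducible constituent of an arithmetic representation and $\sigma\in\pi_1(X)$, then conjugation by some positive power of~$\sigma$ fixes the isomorphism class of~$\tau'$. Indeed, $\pi_1(X_{k'})$ permutes the finitely many geometric constituents of any of its representations.

\section{Uniformity in $\ell$ in arbitrary characteristic}
\label{sec:Upper}

\subsection{Notation.}
\label{ssec:Good}
A \emph{curve of type $(g,r)$} over a scheme~$S$ is the complement of a finite \'etale divisor of degree~$r$ in a smooth proper $S$-curve with geometrically connected fibres of genus~$g$. We say that a curve $X/k$ has \emph{good reduction over~$\F_q$} if, after a finite extension of~$k$, it is the generic fibre of such a curve $\cX\to S$, where $S$ is a normal integral scheme of finite type over~$\Z$ with $S(\F_q)\neq\emptyset$. The case $k=\F_q$ is allowed.

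\begin{theorem}
\label{thm:Main}
There is an effectively computable constant $c(g,r)\geq 1$ such that for every curve $X/k$ of type $(g,r)$ with good reduction over~$\F_q$ and every prime $\ell\nmid q$ we have $N(X,\ell)\leq c(g,r)\log q/\log\ell$.
\end{theorem}

We first prove a Diophantine estimate and a linearization lemma. Throughout this section, $\varepsilon=\log q/\log\ell$.

\subsection{Small divisors.}
\label{ssec:Small}
Let $\alpha_1,\ldots,\alpha_d\in\Zl^\times$ be algebraic integers that generate a number field of degree at most~$D$, and whose complex conjugates all have absolute value at most~$q$. For $I\in\Z^d$ put $|I|=\sum|I_i|$ and $\alpha^I=\prod\alpha_i^{I_i}$, and let $m(I)=v(\alpha^I-1)\in[0,\infty]$. Note that $\{I\mid m(I)\geq m\}$ is a subgroup of~$\Z^d$ for every~$m$.

Suppose $\alpha^I\neq1$. We have Liouville's inequality
\begin{equation}
\label{eq:Liouville}
m(I)\leq 2D\varepsilon\,|I|.
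\end{equation}
To see this, write $I=I^+-I^-$ as the difference of its positive and negative parts. Then $\alpha^{I^+}-\alpha^{I^-}$ is a non-zero algebraic integer of valuation~$m(I)$, and its norm has absolute value at most $(2q^{|I|})^D\leq q^{2D|I|}$.

We also have Yu's theorem (\cite{Yu}, the consequence of the Main Theorem stated on p.~190). With $h$ the absolute logarithmic height, it gives
\begin{equation}
\label{eq:Yu}
m(I)\leq C(d,D)\cdot\ell^D\cdot\prod_{i=1}^d\max\{h(\alpha_i),1\}\cdot\log\max\{|I|,3\},
\end{equation}
where $C(d,D)\geq1$ is explicit and depends only on $d$ and~$D$.

For $j\geq0$, let $M_j$ be the maximum of~$m(I)$ over all~$I$ with $|I|\leq2^j$ and $\alpha^I\neq1$. If there is no such~$I$, put $M_j=0$.

\begin{lemma}
\label{lem:Sum}
We have $\sum_{j\geq0}2^{-j}M_j\leq C_1\varepsilon$, where $C_1$ is effectively computable in terms of $d$ and~$D$.
\end{lemma}

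\begin{proof}
All implied constants in this proof are effective and depend only on $d$ and~$D$. As $h(\alpha_i)\leq\log q$, inequality~\eqref{eq:Yu} gives $M_j\leq(j+2)Q$ with $Q=C(d,D)\ell^Dq^d$. Let $\kappa$ be the least integer with $2^\kappa\geq(\ell Q)^2$. Then
\[
\log_\ell(2^\kappa)\ll1+\varepsilon,\qquad
\sum_{j>\kappa}2^{-j}M_j\leq Q(\kappa+4)2^{-\kappa}\leq4Q\cdot2^{-\kappa/2}\leq4/\ell\ll\varepsilon.
\]

It remains to treat the terms with $j\leq\kappa$. Put $M_{-1}=0$, and let $j_1<\cdots<j_t$ be the indices $j\leq\kappa$ with $M_j>M_{j-1}$. Write $m_0=0$ and $m_a=M_{j_a}$. Then
\begin{equation}
\label{eq:Jumps}
\sum_{j\leq\kappa}2^{-j}M_j\leq2\sum_{a=1}^t2^{-j_a}(m_a-m_{a-1}).
\end{equation}
Choose $I_a\in\Z^d$ with $|I_a|\leq2^{j_a}$ and $m(I_a)=m_a$, and let $\Lambda_a$ be the subgroup generated by $I_a,\ldots,I_t$. These subgroups form a decreasing chain, and $m(I)\geq m_a$ for all $I\in\Lambda_a$. Call an index~$a$ \emph{ordinary} if $m_{a-1}>1$ and $\Lambda_{a-1}$ has the same rank as~$\Lambda_a$.

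The $m_a$ are distinct elements of $\frac1e\Z$ for some $e\leq D$, and the rank drops at most $d-1$ times. So at most $D+d$ indices are not ordinary. By~\eqref{eq:Liouville}, each of these contributes at most $2D\varepsilon$ to the sum on the right in~\eqref{eq:Jumps}.

Let $a$ be ordinary, and put $n_a=[\Lambda_{a-1}:\Lambda_a]$. As $m_{a-1}>1\geq1/(\ell-1)$, we have $m(n_aI_{a-1})=m_{a-1}+v(n_a)$. Since $n_aI_{a-1}\in\Lambda_a$, it follows that
\[
m_a-m_{a-1}\leq v(n_a)\leq\log_\ell n_a.
\]
The groups~$\Lambda_a$ of a given rank~$b$ all have the same saturation in~$\Z^d$. The smallest of them contains $b$ independent vectors~$I$ with $|I|\leq2^\kappa$. Its index in the saturation divides every $b\times b$ minor of these vectors, and is therefore at most~$2^{b\kappa}$. Hence the product of the~$n_a$, taken over the ordinary~$a$ for which $\Lambda_a$ has rank~$b$, is at most~$2^{b\kappa}$. Summing over~$b$, we find
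\[
\sum_{a\text{ ordinary}}(m_a-m_{a-1})\leq d^2\log_\ell(2^\kappa)\ll1+\varepsilon.
\]
Finally, for $a$ ordinary we have $1<m_a\leq2D\varepsilon\cdot2^{j_a}$, so that $2^{-j_a}\leq\min\{1,2D\varepsilon\}$. The total contribution of the ordinary indices to~\eqref{eq:Jumps} is therefore $\ll(1+\varepsilon)\min\{1,2D\varepsilon\}\leq(2D+1)\varepsilon$.
\end{proof}

\subsection{Power series.}
\label{ssec:Series}
Consider the ring $L\langle\!\langle x_1,\ldots,x_d\rangle\!\rangle$ of power series in non-commuting variables. For a word~$w$ in $1,\ldots,d$, let $|w|$ be its length and $x^w$ the corresponding monomial. Given $\theta\geq0$, we call a series $\sum a_wx^w$ without constant term \emph{$\theta$-integral} if
\[
v(a_w)\geq-\theta\,(|w|-1)\qquad\text{for all }w.
\]
It is then also $\theta'$-integral for all $\theta'\geq\theta$. We use the same terminology for commuting variables.

Substituting $\theta$-integral series into a $\theta$-integral series gives a $\theta$-integral series. An automorphism~$\Phi$ given by a substitution is called $\theta$-integral if all $\Phi(x_i)$ are. If moreover $\Phi$ is tangent to the identity, then $\Phi^{-1}=\sum_{j\geq0}(\mathrm{id}-\Phi)^j$ is also $\theta$-integral.

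Let $Z=(Z_1,\ldots,Z_d)$ be a tuple of square matrices with $v(Z)>\theta$. Then every $\theta$-integral series~$f$ converges at~$Z$, we have $v\bigl(f(Z)\bigr)\geq v(Z)$, and evaluation is compatible with substitution.

\begin{lemma}
\label{lem:Linear}
Let $F$ be a $\theta_0$-integral automorphism such that $F(x_i)$ has linear part $\alpha_ix_i$, with $\alpha_1,\ldots,\alpha_d$ as in~\textup{\ref{ssec:Small}}. Assume that whenever $|w|\geq2$ and $\alpha^w=\alpha_i$, we have $|w|=2$ and $x^w$ does not occur in~$F(x_i)$. Put $\theta=\theta_0+4\sum_{j\geq0}2^{-j}M_j$. Then there is a $\theta$-integral automorphism~$\Phi$, tangent to the identity, such that the series $y_i=\Phi(x_i)$ satisfy $F(y_i)=\alpha_iy_i$.
\end{lemma}

\begin{proof}
Define $\theta_{j+1}=\theta_j+2^{-j}M_{j+2}$, so that $\theta_j\leq\theta$ for all~$j$. Starting from $F_0=F$, we construct $\theta_j$-integral automorphisms~$F_j$ such that $F_j(x_i)-\alpha_ix_i$ only has terms of degree $>2^j$.

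Given~$F_j$, let $\sum a_{i,w}x^w$ be the sum of the non-zero terms of~$F_j(x_i)$ with $2^j<|w|\leq2^{j+1}$, and put
\[
\Phi_j(x_i)=x_i+\sum_w\frac{a_{i,w}}{\alpha_i-\alpha^w}\,x^w.
\]
By our assumption the denominators are non-zero. Their valuations are at most $M_{j+2}$, because $|w|+1\leq2^{j+2}$. As $|w|-1\geq2^j$, it follows that $\Phi_j$ is $\theta_{j+1}$-integral.

For $|w|>2^j$ we have $F_j(x^w)\equiv\alpha^wx^w$ modulo terms of degree $>2^{j+1}$. Hence $F_j\Phi_j(x_i)\equiv\alpha_i\Phi_j(x_i)$ modulo such terms, and $F_{j+1}=\Phi_j^{-1}F_j\Phi_j$ has the required properties. The products $\Phi_0\Phi_1\cdots\Phi_j$ are $\theta$-integral and stabilize in each degree. Their limit is the desired~$\Phi$.
\end{proof}

\subsection{Curves over a finite field.}
\label{ssec:Finite}
Let $X_0$ be a curve of type $(g,r)$ over~$\F_q$ with $r\geq1$, all of whose punctures are rational. Let $\pi$ be the maximal pro-$\ell$ quotient of its geometric fundamental group, and let $F$ be the automorphism of~$\pi$ given by conjugation by a lift of the arithmetic Frobenius. Put $d=2g+r-1$.

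\begin{proposition}
\label{prop:Finite}
There is an effectively computable constant $C_2=C_2(d)$ with the following property. Let $\tau\colon\pi\to\GL_n(\cO)$ be a continuous representation that is trivial modulo~$\ell^N$ for some $N>C_2\varepsilon$. If $\tau\circ F^a\cong\tau$ over~$\Ql$ for some $a\geq1$, then $\tau$ is unipotent.
\end{proposition}

\begin{proof}
By \cite{SGA1}, Expos\'e~XIII, 2.12, the pro-$\ell$ group~$\pi$ is free on generators $\gamma_1,\ldots,\gamma_d$, where the $\gamma_i$ with $i>2g$ generate inertia groups at $r-1$ of the punctures. For these~$i$, the element $F(\gamma_i)$ is conjugate to~$\gamma_i^q$. With $t_i=\gamma_i-1$ we have $\cO[\![\pi]\!]=\cO\langle\!\langle t_1,\ldots,t_d\rangle\!\rangle$.

The linear part~$A$ of~$F$ acts on $H=\bigoplus\cO t_i\cong\pi^{\mathrm{ab}}\otimes\cO$. It is multiplication by~$q$ on the span of the $t_i$ with $i>2g$, and the quotient is the Tate module of the Jacobian of the complete curve. By Weil's theorems, $A$ is semisimple and its eigenvalues $\alpha_1,\ldots,\alpha_d$ are as in~\ref{ssec:Small}, with $D=d!$. We number them so that $|\alpha_i|=q^{1/2}$ in every complex embedding for $i\leq2g$, and $\alpha_i=q$ for $i>2g$.

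For each eigenvalue~$\alpha$ choose a basis of $H_\alpha=\ker(A-\alpha)\subset H$, taking the $t_i$ with $i>2g$ as basis of~$H_q$. This gives $x_1,\ldots,x_d\in H$ with $Ax_i=\alpha_ix_i$. The projectors $\prod_{\beta\neq\alpha}(A-\beta)/(\alpha-\beta)$ show that each~$t_i$ is a linear combination of the~$x_j$ with coefficients of valuation at least~$-\delta$, where
\[
\delta=\max_\alpha\sum_{\beta\neq\alpha}v(\alpha-\beta)\leq4dD\varepsilon
\]
by~\eqref{eq:Liouville}. Thus the coefficient of~$x^w$ in~$F(x_i)$ has valuation at least $-\delta|w|$, and $F$ is $2\delta$-integral in the coordinates~$x_i$.

Suppose $\alpha^w=\alpha_i$ with $|w|\geq2$. Comparing absolute values, we see that $i>2g$ and that $w$ consists of two letters, both $\leq2g$. But $F(x_i)$ is conjugate to $(1+x_i)^q-1$, so all its monomials contain~$x_i$, and $x^w$ is not among them. Hence Lemma~\ref{lem:Linear} applies. By Lemma~\ref{lem:Sum}, the resulting~$\Phi$ is $C_2\varepsilon$-integral for $C_2=8dD+4C_1$.

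Let $Z_i=\tau(x_i)$. Then $v(Z)\geq N>C_2\varepsilon$, so the matrices $Y_i=y_i(Z)$ are defined. Choose $u\in\GL_n(\Ql)$ with $\tau\circ F^a=u\tau u^{-1}$. The series $F^a(x_j)$ takes the value $uZ_ju^{-1}$ at~$Z$. Evaluating the identity $F^a(y_i)=\alpha_i^ay_i$ at~$Z$ therefore gives
\[
uY_iu^{-1}=\alpha_i^aY_i.
\]
So a non-zero product~$Y^w$ is an eigenvector for conjugation by~$u$, and its eigenvalue $(\alpha^w)^a$ has complex absolute value at least $q^{a|w|/2}$. There are only finitely many eigenvalues, hence $Y^w=0$ for all sufficiently long words~$w$. In other words, the non-unital algebra~$\mathcal N$ generated by the~$Y_i$ is nilpotent. Since $Z_i$ is the value of $\Phi^{-1}(x_i)$ at $(Y_1,\ldots,Y_d)$, it lies in~$\mathcal N$. Thus $\tau(\pi)\subset1+\mathcal N$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Main}.}
Let $\tau$ be arithmetic and trivial modulo~$\ell^N$, with $N>0$. Its irreducible constituents, with the induced lattices, have the same properties. So we may assume that $\tau$ is irreducible. Its image is a pro-$\ell$ group.

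Take $\cX\to S$ as in~\ref{ssec:Good} and $s\in S(\F_q)$. Specialization identifies the pro-$\ell$ geometric fundamental groups of $X$ and~$\cX_s$, compatibly with the outer action of a decomposition group at~$s$ (\cite{SGA1}, Expos\'e~XIII, 2.9 and~2.10). Hence $\tau$ becomes a representation of the geometric fundamental group of~$\cX_s$ whose class is fixed by a power of Frobenius.

Over an extension of~$\F_q$ whose degree is effectively bounded in terms of $g$ and~$r$, all punctures of~$\cX_s$ are rational and, by the Weil bound, the complete curve has a rational point. We pass to this extension, which multiplies $\varepsilon$ by a bounded factor. If $r=0$ we remove a rational point, which does not change the image of~$\tau$. The theorem now follows from Proposition~\ref{prop:Finite}.\qed

\subsection{Higher dimensions.}
\label{ssec:Bertini}
Let $X/k$ be as in the Introduction, of dimension $e\geq1$. Choose a smooth affine dense open $U\subset X$ with an \'etale map to~$\mathbb A^e$. As $X_\kbar$ is normal, $\pi_1(U_\kbar)\to\pi_1(X_\kbar)$ is surjective. Let $C$ be the inverse image in~$U$ of the intersection of $e-1$ generic hyperplanes. It is a smooth affine curve over a finitely generated purely transcendental extension~$K$ of~$k$.

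By Bertini's theorem (\cite{Jouanolou}, Th\'eor\`eme~6.3), every connected finite \'etale cover of~$U_\kbar$ has irreducible pull-back to~$C_{\bar K}$. So $C$ is geometrically connected and $\pi_1(C_{\bar K})\to\pi_1(X_\kbar)$ is surjective. Arithmetic representations pull back to arithmetic representations, and hence $N(X,\ell)\leq N(C,\ell)$ for all~$\ell$.

\begin{corollary}
\label{cor:General}
For $X/k$ as in the Introduction, there is a constant~$c_X$ such that $N(X,\ell)\leq c_X/\log\ell$ for all $\ell\neq\operatorname{char}(k)$.
\end{corollary}

\begin{proof}
By spreading out, the curve~$C$ has good reduction over some finite field. In characteristic~$0$ it has good reduction over two finite fields of different characteristics. Apply Theorem~\ref{thm:Main}.
\end{proof}

\section{Lower bounds}
\label{sec:Lower}

\begin{theorem}
\label{thm:Lower}
Let $\ell$ be an odd prime, and let $q\equiv1\bmod\ell$ be a prime power. Then there exists $z\in\F_q\setminus\{0,1\}$ such that $X=\PP^1_{\F_q}\setminus\{0,1,z,\infty\}$ has an irreducible arithmetic representation of rank~$2$ that is trivial modulo $q-1$. In particular, $N(X,\ell)\geq v(q-1)$.
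\end{theorem}

We construct the representation as a fixed point of Frobenius, using Hensel's lemma.

\subsubsection{}
Choose $z\in\F_q\setminus\{0,1\}$ such that none of $z$, $1-z$ and $z/(z-1)$ is an $\ell$th power. This is possible: each condition excludes $(q-1)/\ell-1$ of the $q-2$ values, so at most $q-4$ are excluded. Write $(z_1,z_2,z_3)=(0,1,z)$. In the rest of the proof, $(i,j,h)$ runs through the cyclic permutations of $(1,2,3)$. By our choice, $(z_i-z_h)/(z_j-z_h)$ is never an $\ell$th power.

Let $\pi$ and~$F$ be as in~\ref{ssec:Finite}, with $F$ given by a Frobenius lift $\varphi\in\pi_1(X)$. The group~$\pi$ is free on inertia generators $\gamma_1,\gamma_2,\gamma_3$ at the points~$z_i$. Write $\varphi=g_i\varphi_i$, where $g_i$ is in the geometric fundamental group and $\varphi_i$ is in the decomposition group corresponding to~$\gamma_i$. Then $F(\gamma_i)=g_i\gamma_i^qg_i^{-1}$. Let $\sum_b\kappa_{ib}\gamma_b$ be the class of~$g_i$ in~$\pi^{\mathrm{ab}}$, and put $c_h=\kappa_{ih}-\kappa_{jh}\in\Z_\ell$.

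We claim that $c_h$ is a unit. Let $\psi\colon\pi_1(X)\to\mu_\ell\cong\Z/\ell\Z$ be the Kummer character of the function $(T-z_h)/(z_j-z_h)$, where $T$ is the coordinate on~$\PP^1$. It is unramified at $z_i$ and~$z_j$, with $\psi(\varphi_j)=0$ and $\psi(\varphi_i)\neq0$. Hence
\[
c_h\,\psi(\gamma_h)=\psi(g_i)-\psi(g_j)=\psi(\varphi_j)-\psi(\varphi_i)\neq0.
\]

\subsubsection{}
Let $R$ be the $\ell$-adic completion of $\Z_\ell[p_1,p_2,p_3^{\pm1}]$, and let $\langle\,,\rangle$ be the determinant form on~$R^2$. The vectors
\[
u_1=(1,0),\qquad u_2=(0,p_3),\qquad u_3=(-p_1/p_3,\,-p_2)
\]
satisfy $\langle u_i,u_j\rangle=p_h$. Put $e=q-1$, and for $u\in R^2$ let $T_u$ be the transvection $y\mapsto y+e\langle y,u\rangle u$. Modulo any power of~$\ell$, the $T_{u_i}$ generate a nilpotent group of $\ell$-power exponent, and hence a finite $\ell$-group. So $\gamma_i\mapsto T_{u_i}$ defines a continuous homomorphism $\tau\colon\pi\to\SL_2(R)$, which is trivial modulo~$e$.

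Fix $\sqrt q\in\Z_\ell$. Then $\tau\bigl(F(\gamma_i)\bigr)=T_{u_i'}$ with $u_i'=\sqrt q\cdot\tau(g_i)u_i$. We have
\[
\tau(g_i)u_i\equiv u_i+e\sum_b\kappa_{ib}\langle u_i,u_b\rangle u_b\pmod{e^2},
\]
and therefore $\langle u_i',u_j'\rangle\equiv q\,(p_h+e\,c_hp_ip_j)$ modulo~$e^2$. It follows that $E_h=\bigl(\langle u_i',u_j'\rangle-p_h\bigr)/e$ lies in~$R$ and that
\[
E_h\equiv p_h+c_hp_ip_j\pmod\ell.
\]

\subsubsection{}
Choose $s_h\in\F_{\ell^2}^\times$ with $s_h^2=c_h$. Then $p_h=-1/(s_is_j)$ is a solution of $E_1=E_2=E_3=0$ modulo~$\ell$. The Jacobian matrix at this point has diagonal entries~$1$ and off-diagonal entries $\partial E_a/\partial p_b=-p_a/p_b$, so its determinant is $-4\neq0$. By Hensel's lemma the solution lifts to $\cO=W(\F_{\ell^2})$. We specialize $\tau$ at this lift.

Now $\langle u_i',u_j'\rangle=\langle u_i,u_j\rangle$, and $u_1,u_2$ is a basis of~$\cO^2$. Hence there is a $B\in\SL_2(\cO)$ with $Bu_i=u_i'$ for all~$i$, and $\tau\circ F=B\tau B^{-1}$. Sending $\varphi$ to~$B$ extends $\tau$ to $\pi_1(X)=\pi_1(X_{\overline\F_q})\rtimes\widehat\Z$, so $\tau$ is arithmetic. It is irreducible over~$\Ql$, because $T_{u_1}$ and~$T_{u_2}$ have no common eigenline. This proves Theorem~\ref{thm:Lower}.\qed

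\subsection{}
By Linnik's theorem there is an absolute constant $c_0>0$ such that for every $m\geq1$ some prime $q\equiv1\bmod\ell^m$ satisfies $q\leq\ell^{m/c_0}$. For the corresponding curve, Theorem~\ref{thm:Lower} gives $N(X,\ell)\geq m\geq c_0\log q/\log\ell$. This is part~(i) of Theorem~B. Part~(ii) follows from the next result.

\begin{proposition}
Let $\ell$ be a prime and $m\geq1$. There is an integer~$M$ such that $X=\mathbb G_{\mathrm m,\Q}\setminus\mu_M$ has a non-unipotent arithmetic representation over~$\Z_\ell$ that is trivial modulo~$\ell^m$.
\end{proposition}

\begin{proof}
Put $n=(\ell-1)\ell^{m-1}$. The polynomials $(T-1)^n$ and $(1+T+\cdots+T^{\ell-1})^{\ell^{m-1}}$ have no common complex root, and they are congruent modulo~$\ell^m$. Let $A,B\in\GL_n(\Z)$ be their companion matrices. Let $\tau_0$ be the hypergeometric representation of the geometric fundamental group of $\PP^1_\Q\setminus\{0,1,\infty\}$ in $\GL_n(\Z_\ell)$ that has local monodromies $A$, $A^{-1}B$ and~$B^{-1}$ at $\infty$, $1$ and~$0$.

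By Levelt's theorem (\cite{BH}, Proposition~3.3 and Theorem~3.5), $\tau_0$ is absolutely irreducible. It is determined over~$\Ql$ by the characteristic polynomials at $0$ and~$\infty$, together with the fact that the monodromy at~$1$ is a pseudo-reflection. Up to conjugacy, $\Gal(\overline\Q/\Q)$ raises the local monodromies to powers given by the cyclotomic character, and this preserves these data. So the class of~$\tau_0$ is Galois invariant. For a semisimple representation this implies that it is arithmetic (\cite{Litt2}, Section~3.1).

As $A\equiv B$ modulo~$\ell^m$, the reduction of~$\tau_0$ modulo~$\ell^m$ is unramified at~$1$ and has cyclic image, say of order~$M$. The pull-back of~$\tau_0$ to~$X$ under $T\mapsto T^M$ is thus arithmetic and trivial modulo~$\ell^m$. It is semisimple by Clifford's theorem, and it has non-trivial monodromy at~$1$. Hence it is not unipotent.
\end{proof}

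\section{Congruences with a representation of geometric origin}
\label{sec:FM}

\subsection{}
Following Litt~\cite{Litt2}, we view arithmetic representations as periodic points of Frobenius on a deformation space. Frobenius is not known to act semisimply on the tangent space, so we cannot argue as in Lemma~\ref{lem:Linear}. Instead we eliminate the variables in a suitable order.

\begin{proposition}
\label{prop:Periodic}
Let $P\in\Q[T]$ be a non-zero polynomial whose complex roots all have absolute value $>1$. There are constants $c$ and~$\ell_0$, depending only on~$P$, with the following property. Let $\ell\geq\ell_0$, and let $F$ be an automorphism of the formal disc $\operatorname{Spf}\cO[\![x_1,\ldots,x_d]\!]$ that fixes the origin, such that the characteristic polynomial of its linear part divides~$P$. Then the origin is the only periodic point $\xi\in\cO^d$ of~$F$ with $v(\xi)>c/\log\ell$.
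\end{proposition}

\begin{proof}
Choose $\ell_0\geq3$ such that every $\ell\geq\ell_0$ is unramified in the splitting field of~$P$, and such that the distinct roots of~$P$ in~$\Ql$ are units with distinct reductions. Let $\alpha_1,\ldots,\alpha_d$ be the eigenvalues of the linear part of~$F$, and fix a complex embedding of the field they generate. Write $\alpha_i=\zeta_iu_i$, where $\zeta_i$ is a root of unity of order prime to~$\ell$ and $m_i=v(u_i-1)>0$. Then $1\leq m_i<\infty$. After clearing denominators, the proof of~\eqref{eq:Liouville} gives a constant $c_1=c_1(P)$ such that
\begin{equation}
\label{eq:Liouville2}
v(\alpha^I-\alpha_i)\leq c_1(|I|-1)/\log\ell\qquad\text{if $I\in\Z_{\geq0}^d$, $|I|\geq2$ and $\alpha^I\neq\alpha_i$.}
\end{equation}

The automorphisms that fix the origin form a profinite group with an open pro-$\ell$ subgroup. So in the closure of~$\langle F\rangle$ we can write $F=\omega U$, where $\omega$ has finite order prime to~$\ell$ and $U$ generates a pro-$\ell$ group. By averaging over~$\langle\omega\rangle$ we may choose the coordinates such that $\omega(x)=(\zeta_1x_1,\ldots,\zeta_dx_d)$. We may further arrange that the linear part of~$U$ is upper triangular, with diagonal entries~$u_i$. Coordinate changes over~$\cO$ that fix the origin do not affect~$v(\xi)$. As $U$ commutes with~$\omega$, its $i$th component~$U_i$ only contains monomials~$x^I$ with $\zeta^I=\zeta_i$. In particular its linear part is block diagonal, where a \emph{block} is a maximal set of indices with the same~$\alpha_i$.

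Let $\xi$ be periodic for~$F$, and hence for~$U$. Put $\eta=2/(\ell-1)\leq1$. We first show that $U(\xi)=\xi$ if $v(\xi)\geq2d\eta$. Substitute $x_i=b_iz_i$ with $v(b_i)=(d+i)\eta$. In the coordinates~$z_i$, the map~$U$ is given by restricted power series over~$\cO$ and is congruent to the identity modulo~$\ell^\eta$. As $\eta>1/(\ell-1)$, Theorem~1 of~\cite{Poonen} says that $a\mapsto U^a(\xi)$ is given by restricted power series in~$a$. It takes the value~$\xi$ for infinitely many integers~$a$, so by Strassmann's theorem it is constant.

It remains to study the equations $f_i=U_i(x)-x_i=0$. More generally, let $J$ be a union of blocks, and consider a system $(f_i)_{i\in J}$ of $\theta$-integral series in the variables~$x_J=(x_i)_{i\in J}$. We assume that $f_i$ has the same linear part as $U_i(x)-x_i$ and only contains monomials with $\zeta^I=\zeta_i$. Let $m=\min_{i\in J}m_i$. Among the blocks in~$J$ with $m_i=m$, let $B$ be one for which $|\alpha_i|$ is minimal.

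Let $i\in B$, and let $x^I$ be a monomial of degree $\geq2$ in~$f_i$. Then $\alpha^I/\alpha_i=u^I/u_i$, so $v(\alpha^I-\alpha_i)\geq m$. Moreover, $\alpha^I\neq\alpha_i$. For otherwise $u^I=u_i$, so that some index~$j$ occurring in~$I$ has $m_j=m$. But also $|\alpha_j|<|\alpha^I|=|\alpha_i|$, contrary to the choice of~$B$. Hence \eqref{eq:Liouville2} gives
\begin{equation}
\label{eq:Degree}
m\leq c_1(|I|-1)/\log\ell.
\end{equation}
The linear part of $(f_i)_{i\in B}$ is an integral matrix whose determinant has valuation $m\cdot\#B$. Multiplying by its inverse, we can write the equations with index in~$B$ as
\[
x_B=G(x_B,x_{J\setminus B}),
\]
where $G$ only has terms of degree $\geq2$. By~\eqref{eq:Degree}, $G$ is $\theta'$-integral for $\theta'=\theta+c_1\cdot\#B/\log\ell$.

Iteration gives a formal solution $x_B=H(x_{J\setminus B})$. It is $\theta'$-integral and $\omega$-equivariant, and it only has terms of degree $\geq2$. If $\xi$ is a zero of the system with $v(\xi)>\theta'$, then $y\mapsto G(y,\xi_{J\setminus B})$ is a strict contraction of the ball $v(y)\geq v(\xi)$, and so $\xi_B=H(\xi_{J\setminus B})$. Substituting $H$ into the other equations, we obtain a $\theta'$-integral system of the same kind, indexed by $J\setminus B$, of which $\xi_{J\setminus B}$ is a zero.

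We start with $J=\{1,\ldots,d\}$ and $\theta=0$, and eliminate the blocks one after another. For the last block we have $H=0$. Substituting back, we conclude that every fixed point of~$U$ with $v(\xi)>c_1d/\log\ell$ is zero. As $d\leq\deg(P)$ and $2d\eta\leq4d/\log\ell$, we can take $c=\deg(P)\cdot\max\{c_1,4\}$.
\end{proof}

\subsection{Proof of Theorem C.}
By~\ref{ssec:Bertini} we may assume that $X$ is a smooth affine curve. After a finite extension of~$k$, it extends to a curve $\cX\to S$ as in~\ref{ssec:Good}, and $f$ extends to a smooth proper morphism over~$\cX$. Let $V_\ell=\mathrm{R}^if_*\Ql$ and $W_\ell=\End(V_\ell)$. These are lisse sheaves on $\cX[1/\ell]$.

\subsubsection{}
\label{sssec:Eigen}
By Deligne~\cite{WeilII}, Section~3.3, the sheaf~$W_\ell$ is pure of weight~$0$, and its Frobenius polynomials have rational coefficients independent of~$\ell$. For a closed point~$s$ of $S[1/\ell]$, the cohomology $\HH^j_{\mathrm c}(\cX_{\bar s},W_\ell)$ is zero for $j=0$, has weights $\leq1$ for $j=1$, and is pure of weight~$2$ for $j=2$. So there is no cancellation in the $L$-function. Hence the characteristic polynomials of Frobenius on these spaces have rational coefficients independent of~$\ell$.

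In particular, the Euler characteristic of~$W_\ell$ on a closed fibre is independent of~$\ell$. We shrink~$S$ such that it is constant for one~$\ell$ that is invertible on~$S$. By constructibility it is then constant on all fibres over $S[1/\ell]$, for every~$\ell$. Equivalently, the total Swan conductor at the punctures is constant. By Deligne's semicontinuity theorem (\cite{Laumon}, Corollaire~2.1.2), the higher direct images with compact support of~$W_\ell$ are then lisse on $S[1/\ell]$.

Fix a closed point $s\in S$, with residue field~$\F_q$, and let $\sigma\in\pi_1(X)$ be a lift of a geometric Frobenius at~$s$. By Poincar\'e duality, for $\ell\nmid q$ the characteristic polynomial of~$\sigma$ on $\HH^1(X_\kbar,W_\ell)$ has rational coefficients independent of~$\ell$, and its roots have absolute value at least~$q^{1/2}$. Put $\varphi=\sigma^{b!}$, where $b$ is the rank of~$V_\ell$, and let $P$ be the characteristic polynomial of~$\varphi$ on this space. Let $c$ and~$\ell_0$ be given by Proposition~\ref{prop:Periodic}. We may assume that $\ell_0>\max\{b,q\}$.

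\subsubsection{}
Let $\rho$ and~$\tau$ be as in the theorem. The representation~$V_\ell$ of $\pi_1(X_\kbar)$ is semisimple (\cite{WeilII}, Corollaire~3.4.13). So the image of the group algebra in~$W_\ell$ is a product of at most~$b$ matrix algebras, one of which is $\End(\rho)\otimes\Ql$. These factors are permuted by~$\sigma$. Hence $\varphi$ preserves $\End(\rho)\otimes\Ql$, and acts on it as conjugation by a matrix~$u$ such that $\rho(\varphi\gamma\varphi^{-1})=u\rho(\gamma)u^{-1}$. As the reduction~$\bar\rho$ is irreducible, we may scale~$u$ such that $u\in\GL_n(\cO)$.

Geometrically, $\End(\rho)\otimes\Ql$ is a direct summand of~$W_\ell$. So its~$\HH^1$ embeds $\varphi$-equivariantly in $\HH^1(X_\kbar,W_\ell)$, and the characteristic polynomial of~$\varphi$ on it divides~$P$.

\subsubsection{}
Let $R$ be the universal deformation ring over~$\cO$ of the representation~$\bar\rho$ of $\pi_1(X_\kbar)$; see~\cite{Mazur}. As $X_\kbar$ is an affine curve, $\HH^1\bigl(\pi_1(X_\kbar),\End(\bar\rho)\bigr)$ is finite and the corresponding~$\HH^2$ vanishes. Hence $R\cong\cO[\![x_1,\ldots,x_d]\!]$, and we may take $\rho$ as the origin. Sending a deformation~$\rho'$ to
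\[
\gamma\mapsto u\,\rho'(\varphi^{-1}\gamma\varphi)\,u^{-1}
\]
defines an automorphism~$F$ of $\operatorname{Spf}R$ that fixes the origin. Its linear part is the action of~$\varphi$ on $\HH^1\bigl(X_\kbar,\End(\rho)\bigr)$.

As $\ell>n$, the congruence of traces implies that $\bar\tau\cong\bar\rho$. So $\tau$ is irreducible and defines a point~$\xi$ of $\operatorname{Spf}R$. The ring~$R$ is topologically generated by the traces of the universal deformation (\cite{Mazur}, Section~1.8), and therefore $v(\xi)\geq N$. As $\tau$ is arithmetic, its trace is fixed by a power of~$\varphi$, so for the same reason $\xi$ is periodic. Proposition~\ref{prop:Periodic} now gives $\xi=0$, which means that $\tau\cong\rho$.\qed

\end{document}
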